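\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\GL{{\rm GL}}
\def\SU{{\rm SU}}
\def\tr{\operatorname{tr}}
\def\codim{\operatorname{codim}}
\def\re{\operatorname{Re}}

\begin{document}

\title{The minimal conductor of an automorphic abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smallest conductor of an automorphic abelian variety over $\Q$ in every dimension $g$. It is $11^g$, and it is attained only in the isogeny class of $X_0(11)^g$. This is the sharp form of Mestre's inequality $N>10^g$. If $X_0(11)$ is not an isogeny factor, the bound becomes $13^g$, with equality only for the powers of $J_1(13)$. These statements follow from an unconditional theorem: a cuspidal automorphic representation of $\GL_{2g}$ over $\Q$ of motivic weight one has conductor greater than $13^2$ if $g=2$, and greater than $14^g$ if $g\geq 3$. The proof compares the contributions of the primes $2,3,5,7$ to the explicit formulas for the standard and the Rankin--Selberg $L$-functions.
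\end{abstract}

\maketitle

\section*{Introduction}

In 1986 J.-F.~Mestre \cite{Mestre} applied the explicit formula of A.~Weil \cite{Weil} to an abelian variety $A$ of dimension $g\geq 1$ over $\Q$. Assuming that $L(A,s)$ is entire and satisfies the expected functional equation, he obtained for the conductor $N_A$ the inequality
\begin{equation}\label{mestre}
N_A>10^g .
\end{equation}
His computation allows a constant slightly larger than $10$. On the other hand, the $g$-th power of the elliptic curve $X_0(11)$ has conductor $11^g$. This leaves open whether these powers are extremal, that is, whether
\begin{equation}\label{question}
N_A\geq 11^g
\end{equation}
holds in every dimension. For $g=1$ it is a consequence of modularity. For $g=2$ one can search by computer for Dirichlet series with the prescribed functional equation \cite{FKL,BS}, and the list of conductors found in \cite{FKL} begins with $121,154,165,169$. Such a search treats one dimension at a time.

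We prove \eqref{question} for all $g$, determine the case of equality, and find the next minimum. Like \eqref{mestre}, the result needs a hypothesis on $A$. We assume that $A$ is \emph{automorphic}, meaning that its $\ell$-adic cohomology is a sum of representations attached to cuspidal automorphic representations (Definition \ref{defaut}). This hypothesis is stronger than Mestre's. The Langlands reciprocity conjecture predicts it for every $A$.

\begin{thm}\label{main}
Let $A$ be an automorphic abelian variety of dimension $g$ over $\Q$, and let $e\geq0$ be the largest integer such that $X_0(11)^e$ is an isogeny factor of $A$.

$(i)$ One has $N_A\geq 11^g$, with equality if and only if $A$ is isogenous to $X_0(11)^g$.

$(ii)$ More precisely $N_A\geq 11^e\,13^{g-e}$, with equality if and only if $g-e$ is even and $A$ is isogenous to $X_0(11)^e\times J_1(13)^{(g-e)/2}$.
\end{thm}

All isogenies are over $\Q$. The theorem is deduced from a statement which involves no conjecture. Let $\mathrm I$ be the two-dimensional representation of the Weil group of $\R$ induced by the character $z\mapsto z/|z|$ of $\C^*$. We say that a unitary cuspidal automorphic representation $\pi$ of $\GL_{2g}$ over $\Q$ has \emph{motivic weight one} if the Langlands parameter of $\pi_\infty$ is $\mathrm I^{\oplus g}$. For $g=1$ these representations correspond to the newforms of classical weight $2$, with any character, and the conductor $N(\pi)$ is the level.

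\begin{thm}\label{mainaut}
Let $\pi$ be a cuspidal automorphic representation of $\GL_{2g}$ over $\Q$ of motivic weight one. Then
\[
N(\pi)>13^2\quad\text{if } g=2,\qquad\qquad N(\pi)>14^g\quad\text{if } g\geq 3 .
\]
Moreover, as $g$ varies, only finitely many such $\pi$ satisfy $N(\pi)\leq (14.5)^g$.
\end{thm}

Neither the Riemann hypothesis nor the Ramanujan conjecture is used, and $\pi$ is not assumed to be self-dual.

The proof of \eqref{mestre} discards the sum over the zeros of $L(A,s)$ and bounds the sum over the primes by the Weil estimates. It cannot reach \eqref{question}, because the discarded sum is strictly positive for $X_0(11)$ itself (Remark \ref{linear}). One needs an inequality which distinguishes a cuspidal representation from a sum of $g$ copies of a representation of $\GL_2$. The Rankin--Selberg function $L(s,\pi\times\tilde\pi)$ does this, since its pole at $s=1$ is simple in the first case and has order $g^2$ in the second.

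The use of this function goes back to Serre and Odlyzko for Artin representations \cite{Poitou1,Odlyzko}. It was developed for automorphic representations by Miller \cite{Miller}, Chenevier and Lannes \cite[Chap.~9]{CL}, Chenevier \cite{Chenevier} and Lachauss\'ee \cite{Lachaussee}. In motivic weight one, the inequality of \cite{Chenevier} leads to the constant $2\pi e^\gamma=11.19\ldots$ as $g\to\infty$. It thus excludes $N(\pi)\leq 11^g$ for large $g$, but it is weaker in small dimension, and it does not reach $13$.

We keep the prime terms in both explicit formulas. If the conductor is small, the first formula forces a weighted sum of the coefficients of $\pi$ at the first few primes to be negative and of size comparable to $g$. The squared moduli of the same coefficients enter the second formula, where they force the conductor to be large. The two formulas were used together for Artin conductors by Pizarro-Madariaga \cite{Pizarro}, and the Cauchy--Schwarz inequality is applied to prime terms in \cite[Chap.~9]{CL}. Here we use two different test functions. The first has a fixed small support, and the support of the second grows with $g$.

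In Section \ref{secttest} we compute the archimedean terms for Odlyzko's family $f_k$ of test functions. Section \ref{sectlocal} contains two local inequalities, valid at every prime, which compare the coefficients and the conductors of $\pi$ and $\pi\times\tilde\pi$. In Section \ref{sectquad} we eliminate the coefficients and obtain, for $x=\frac1g\log N(\pi)$, the quadratic inequality
\begin{equation}\label{quadintro}
(\alpha-x)_+^2\leq S(k)\left(\Big(4-\frac 2g\Big)x-\beta(k)+\frac{16}{\pi k g^2}\right),\qquad 0<k\leq \tfrac43 .
\end{equation}
Here $y_+=\max(y,0)$, and $\alpha$, $\beta(k)$, $S(k)$ are explicit and independent of the representation. These constants are evaluated in Section \ref{sectconstants}, where Theorem \ref{mainaut} is proved. All the numerical input is listed in two small tables and can be checked with a pocket calculator. Theorem \ref{main} is deduced in Section \ref{sectav}. Appendix \ref{appexplicit} fixes the normalization of the explicit formula and recalls the analytic properties that we use.

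\numberwithin{thm}{section}

\section{The test functions $f_k$ and the archimedean term}\label{secttest}

In this section we turn the explicit formula into an inequality whose archimedean term is an elementary series. The test functions are those of Odlyzko (see \cite{Poitou2,Mestre}). Let
\begin{equation}\label{phi}
\varphi(t):=\Big(1-\frac t\pi\Big)\cos t+\frac{\sin t}{\pi}\quad (0\leq t\leq\pi),\qquad \varphi(t):=0\quad (t\geq \pi).
\end{equation}
For $k>0$ and $a>0$ we set
\[
f_k(y):=\varphi(k|y|),\qquad m_k(a):=\int_0^\infty (1-f_k(y))\,e^{-ay}\,dy .
\]

\begin{lem}\label{lemtest}
$(i)$ The function $f_k$ is of class $C^2$, decreases strictly from $1$ to $0$ on $[0,\pi/k]$, and has a nonnegative Fourier transform. Its integral over $\R$ is $8/(\pi k)$.

$(ii)$ One has
\begin{equation}\label{mk}
m_k(a)=\frac{k^2}{a(a^2+k^2)}-\frac{2k^3}{\pi}\,\frac{1+e^{-\pi a/k}}{(a^2+k^2)^2},\qquad 0\leq m_k(a)\leq \frac{k^2}{a^3}.
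\end{equation}
\end{lem}

\begin{proof}
$(i)$ On $[0,\pi]$ one has $\varphi'(t)=-(1-t/\pi)\sin t$, which gives the regularity and the monotonicity. Moreover $f_1=\frac 2\pi\, u*u$, where $u(y)=\cos y$ for $|y|\leq \pi/2$ and $u(y)=0$ otherwise. Since $u$ is real and even, $\widehat f_1=\frac2\pi\,\widehat u^{\,2}\geq 0$. The value at the origin is $8/\pi$, and the general case follows by scaling.

$(ii)$ On $[0,\pi/k]$ one has $f_k''+k^2f_k=\frac{2k^2}{\pi}\sin ky$, with $f_k(0)=1$ and $f_k'(0)=0$. Taking Laplace transforms gives
\[
(a^2+k^2)\int_0^\infty f_k(y)e^{-ay}dy-a=\frac{2k^3}{\pi}\,\frac{1+e^{-\pi a/k}}{a^2+k^2}.
\]
This proves the formula for $m_k(a)$ and its upper bound. The lower bound follows from $f_k\leq1$.
\end{proof}

Let $\Lambda$ be the von Mangoldt function and $\psi=\Gamma'/\Gamma$. For $n\geq2$ and $\mu\geq0$ we put
\begin{equation}\label{wJ}
w(n):=\frac{4\Lambda(n)}{n+1},\qquad
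J_k(\mu):=2\log\pi-2\psi\Big(\frac{1+\mu}{2}\Big)-4\sum_{j\geq0}m_k(\mu+1+2j).
\end{equation}

\begin{prop}\label{propineq}
Let $L(s)$ be as in Appendix \ref{appexplicit}, with conductor $q$, shifts $\mu_1,\dots,\mu_d$, coefficients $c(n)$ and a pole of order $r\in\{0,1\}$ at $s=1$. Then for every $k>0$
\begin{equation}\label{basic}
\sum_{n\geq2} w(n)f_k(\log n)\re c(n)\leq \log q+\frac{16\,r}{\pi k}-\sum_{j=1}^d J_k(\mu_j).
\end{equation}
\end{prop}

\begin{proof}
We apply \eqref{explicit} to $F(y)=f_k(y)/\cosh(y/2)$. On the lines $\re s=0$ and $\re s=1$ one has, with $t=\operatorname{Im}s$,
\[
\re\Phi(s)=\int_\R f_k(y)\cos(ty)\,dy\geq0 .
\]
The harmonic function $\re\Phi$ is bounded on the strip between these lines, so it is nonnegative there. Hence the sum over the zeros is nonnegative. By Lemma \ref{lemtest}, $\Phi(0)=\Phi(1)=8/(\pi k)$. The prime terms take the stated form because $n^{1/2}\cosh(\frac12\log n)=(n+1)/2$.

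It remains to identify the archimedean term. One has
\[
\frac{F(y)\,e^{-(\mu+1/2)y}}{1-e^{-y}}=f_k(y)\,\frac{e^{-\mu y}}{\sinh y},\qquad
\frac{e^{-\mu y}}{\sinh y}=2\sum_{j\geq0}e^{-(\mu+1+2j)y}.
\]
After the substitution $v=2y$, Gauss's integral for $\psi$ gives
\[
\int_0^\infty\Big(\frac{e^{-\mu y}}{\sinh y}-\frac{e^{-y}}{y}\Big)dy=-\log2-\psi\Big(\frac{1+\mu}2\Big).
\]
Write $f_k=1-(1-f_k)$ and integrate the series, whose terms are nonnegative, term by term. This shows that the quantity $J_F(\mu)$ of \eqref{JF} equals $J_k(\mu)$.
\end{proof}

\section{Local comparison of $\pi$ and $\pi\times\tilde\pi$}\label{sectlocal}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_m$ over $\Q$. We define $a(n)$ and $b(n)$ on prime powers by
\[
-\frac{L'}{L}(s,\pi)=\sum_n\frac{\Lambda(n)a(n)}{n^s},\qquad
-\frac{L'}{L}(s,\pi\times\tilde\pi)=\sum_n\frac{\Lambda(n)b(n)}{n^s}.
\]
The primes $2,3,5,7$ may divide $N(\pi)$, so we need a comparison which holds at ramified places as well. Both parts of the next proposition are known. The first is a case of an inequality of Brumley \cite[Appendix]{ST}, and the second is due to Bushnell and Henniart \cite[Appendix]{BTZ}. We include short proofs.

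\begin{prop}\label{proplocal}
$(i)$ For every prime power $n$ one has $b(n)\geq |a(n)|^2$.

$(ii)$ One has $N(\pi\times\tilde\pi)\leq N(\pi)^{2m-2}$.
\end{prop}

\begin{proof}
Fix a prime $p$. Let $W$ be the Weil group of $\Q_p$, let $I\subset W$ be the inertia group, and let $\phi\in W$ be a geometric Frobenius element. The local Langlands correspondence \cite{HT,Henniart} attaches to $\pi_p$ a semisimple representation $V$ of $W\times \SU(2)$ of dimension $m$. The local factors and conductors of $\pi$ and $\pi\times\tilde\pi$ at $p$ are those of $V$ and $V\otimes V^\vee$. As $\pi_p$ is unitary, $V^\vee$ is isomorphic to the complex conjugate of $V$.

$(i)$ Write $V=\bigoplus_{j\geq0}V_j\otimes {\rm Sym}^j$, where the $V_j$ are representations of $W$. Then
\[
L(s,V)=\prod_j\det\big(1-p^{-s-j/2}\phi\mid V_j^I\big)^{-1}.
\]
For $n=p^\nu$ and $t=n^{-1/2}$ this gives $a(n)=\sum_jt^j\tr(\phi^\nu\mid V_j^I)$. The function
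\[
D(u):=\det(1-tu)^{-1}=\sum_{j\geq0}t^j\tr{\rm Sym}^j(u),\qquad u\in\SU(2),
\]
is positive and has integral $1$. By the orthogonality of characters,
\[
a(n)=\int_I\int_{\SU(2)}\tr V(\phi^\nu\sigma,u)\,D(u)\,du\,d\sigma ,
\]
where both Haar measures have mass $1$. The same formula, applied to $V\otimes\overline V$, expresses $b(n)$ as the integral of $|\tr V(\phi^\nu\sigma,u)|^2$ against the same probability measure. The Cauchy--Schwarz inequality gives $(i)$.

$(ii)$ We begin with a remark of linear algebra. Let $\mathcal S$ be a set of endomorphisms of $V$. Suppose that their common kernel $K$ has codimension $c$, and that the sum $R$ of their images has dimension $c$. We claim that the commutant of $\mathcal S$ has codimension at most $(2m-2)c$ in ${\rm End}(V)$.

This is clear for $c=0$, so let $c\geq1$. The maps $V\to V/R\to K\subset V$ are annihilated on both sides by $\mathcal S$. They form a space of dimension $(m-c)^2$, which does not contain the identity. The codimension of the commutant is therefore at most
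\[
m^2-(m-c)^2-1=2mc-(c^2+1)\leq (2m-2)c .
\]

Let $X$ be the nilpotent endomorphism of $V$ given by the raising operator of $\mathfrak{sl}_2(\C)$, and let $I^v$, $v>0$, be the ramification groups in the upper numbering. The conductor exponent of $V$ is (see \cite{Tate})
\begin{equation}\label{condexp}
\codim(V^I\cap\ker X)+\int_0^\infty\codim V^{I^v}\,dv .
\end{equation}
For $V\otimes V^\vee={\rm End}(V)$, the subspaces occurring in \eqref{condexp} are the commutants of the sets
\[
\{X\}\cup\{\sigma-1:\sigma\in I\}\qquad\text{and}\qquad\{\sigma-1:\sigma\in I^v\}.
\]
The group $I$ acts through a finite quotient and commutes with $X$. For the first set one thus has $K=V^I\cap\ker X$ and $R=V'\oplus X(V^I)$, where $V'$ is the $I$-stable complement of $V^I$. For the second set $K=V^{I^v}$, and $R$ is its $I^v$-stable complement. In both cases $\dim R=\codim K$. By the claim, the conductor exponent of ${\rm End}(V)$ is at most $2m-2$ times that of $V$.
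\end{proof}

\section{The quadratic inequality}\label{sectquad}

From now on $\pi$ is a cuspidal representation of $\GL_{2g}$ of motivic weight one, and $x:=\frac 1g\log N(\pi)$. The representation $\mathrm I\otimes \mathrm I$ is the sum of the representations induced from $\C^*$ by $(z/|z|)^2$ and by the trivial character. Hence, with $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$,
\begin{equation}\label{gamma}
L(s,\pi_\infty)=\Gamma_\C(s+\tfrac12)^g,\qquad
L(s,\pi_\infty\times\tilde\pi_\infty)=\big(\Gamma_\C(s)\,\Gamma_\C(s+1)\big)^{g^2}.
\end{equation}

For the standard $L$-function we fix the test function $f_{4/3}$. Since $\log 9<3\pi/4<\log 11$, the prime powers $n$ with $f_{4/3}(\log n)\neq0$ form the set
\[
\mathcal N:=\{2,3,4,5,7,8,9\}.
\]
For the Rankin--Selberg function we use $f_k$ with $0<k\leq\frac43$, so that $f_k(\log n)>0$ for $n\in\mathcal N$. The classical values of $\psi$ at $\frac12$, $\frac34$ and $1$ give the following expressions for the constants in \eqref{quadintro}:
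\begin{align}
\alpha&:=J_{4/3}(\tfrac12)=2\log(8\pi)+2\gamma-\pi-4\sum_{j\geq0}m_{4/3}(\tfrac32+2j),\label{alpha}\\
\beta(k)&:=J_k(0)+J_k(1)=4\log(2\pi)+4\gamma-4\sum_{j\geq1}m_k(j),\label{beta}\\
S(k)&:=\sum_{n\in\mathcal N}w(n)\,\frac{f_{4/3}(\log n)^2}{f_k(\log n)}.\label{S}
\end{align}

\begin{prop}\label{propquad}
For $0<k\leq\frac43$ one has
\begin{equation}\label{quad}
(\alpha-x)_+^2\leq S(k)\,R_g(k,x),\qquad R_g(k,x):=\Big(4-\frac 2g\Big)x-\beta(k)+\frac{16}{\pi k g^2}.
\end{equation}
\end{prop}

\begin{proof}
The completed standard $L$-function is entire. By \eqref{gamma} and Proposition \ref{propineq},
\begin{equation}\label{first}
g(\alpha-x)\leq-\sum_{n\in\mathcal N}w(n)f_{4/3}(\log n)\re a(n).
\end{equation}
Next we apply Proposition \ref{propineq} to $L(s,\pi\times\tilde\pi)$, with $r=1$. By Proposition \ref{proplocal}$(i)$ all the prime terms are nonnegative. We omit those with $n\notin\mathcal N$ and replace $b(n)$ by $|a(n)|^2$ in the others. By Proposition \ref{proplocal}$(ii)$, $\log N(\pi\times\tilde\pi)\leq(4g-2)gx$. Thus
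\begin{equation}\label{second}
\sum_{n\in\mathcal N}w(n)f_k(\log n)\,|a(n)|^2\leq(4g-2)gx+\frac{16}{\pi k}-g^2\beta(k)=g^2R_g(k,x).
\end{equation}
By the Cauchy--Schwarz inequality, the square of the right-hand side of \eqref{first} is at most $S(k)$ times the left-hand side of \eqref{second}. Dividing by $g^2$ gives \eqref{quad}.
\end{proof}

\begin{rem}\label{linear}
The normalizations can be tested on the newform of level $11$. For $n\in\mathcal N$, in increasing order, its coefficients $a(n)$ are
\[
-\sqrt2,\quad -1/\sqrt3,\quad 0,\quad 1/\sqrt5,\quad -2/\sqrt7,\quad \sqrt2,\quad -5/3 .
\]
The two sides of \eqref{first} are then approximately $1.08$ and $1.09$. Their difference is the sum over the zeros. For any nonzero test function with $\re\Phi\geq0$ on the critical strip, this sum is strictly positive, since $\re\Phi>0$ in the open strip by the maximum principle. This is why discarding the zeros of the standard $L$-function alone cannot give the constant $11$.
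\end{rem}

\section{Computation of the constants}\label{sectconstants}

We need \eqref{quad} for $k=\frac23$, for $k=\frac12$, and for small $k$. In the last case the upper bound in \eqref{mk} is enough.

\subsection{The numerical values}

\begin{fact}\label{numbers}
$(i)$ One has $\alpha>3.479$, $\beta(\frac23)>8.510$ and $\beta(\frac12)>8.893$. For every $k>0$ one has $\beta(k)>9.660-4\zeta(3)k^2$.

$(ii)$ One has $S(\frac23)<0.715$, and $S(k)<0.668$ for $0<k\leq\frac12$. Moreover $\lim_{k\to0}S(k)<0.611$.
\end{fact}

\begin{proof}
$(i)$ The constant terms in \eqref{alpha} and \eqref{beta} satisfy
\[
2\log(8\pi)+2\gamma-\pi>4.46118,\qquad 4\log(2\pi)+4\gamma>9.66037 .
\]
We evaluate the first four terms of each series by \eqref{mk}. For the remaining terms we use $m_k(a)\leq k^2a^{-3}$ and the convexity of $a^{-3}$, which gives
\[
\sum_{j\geq4}(\tfrac32+2j)^{-3}\leq\frac12\int_{17/2}^\infty\frac{da}{a^3}=\frac1{289},\qquad
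\sum_{j\geq5}j^{-3}\leq\int_{9/2}^\infty\frac{da}{a^3}=\frac2{81}.
\]
Every entry of the following table is an upper bound.
\[
\begin{array}{c|cccc|c|c}
\text{series}&\multicolumn{4}{c|}{\text{first four terms}}&\text{tail}&\text{sum}\\ \hline
m_{4/3}(\frac32+2j)&0.19853&0.02854&0.00863&0.00364&0.00616&0.24550\\
m_{2/3}(j)&0.21648&0.04045&0.01358&0.00606&0.01098&0.28755\\
m_{1/2}(j)&0.14898&0.02501&0.00808&0.00355&0.00618&0.19180
\end{array}
\]
Hence $\alpha>3.47918$, $\beta(\frac23)>8.51017$ and $\beta(\frac12)>8.89317$. The bound for general $k$ follows directly from \eqref{mk}.

$(ii)$ From \eqref{phi} and \eqref{wJ} one obtains
\[
\begin{array}{r|cccc}
n&2&3&4&5\\ \hline
w(n)\leq&0.9242&1.0987&0.5546&1.0730\\
f_{4/3}(\log n)\leq&0.6793&0.3730&0.1934&0.0948\\
f_{2/3}(\log n)\geq&0.9053&0.7830&0.6792&0.5941\\
f_{1/2}(\log n)\geq&0.9449&0.8699&0.8029&0.7451
\end{array}
\]
For $n=7,8,9$ and $k\leq\frac23$, monotonicity gives
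\[
f_{4/3}(\log n)\leq f_{4/3}(\log7)<0.0169,\qquad f_k(\log n)\geq f_{2/3}(\log 9)>0.3729 .
\]
Since $w(7)+w(8)+w(9)<1.721$, these three terms contribute less than $0.0014$ to \eqref{S}. Therefore
\begin{align*}
S(\tfrac23)&<0.4711+0.1953+0.0306+0.0163+0.0014<0.715,\\
S(\tfrac12)&<0.4514+0.1758+0.0259+0.0130+0.0014<0.668 .
\end{align*}
As $k$ decreases to $0$, each $f_k(\log n)$ increases to $1$. So $S(k)$ decreases, and its limit is less than $0.4265+0.1529+0.0208+0.0097+0.0005<0.611$.
\end{proof}

\subsection{Proof of Theorem \ref{mainaut}}

The left-hand side of \eqref{quad} is nonincreasing in $x$, and the right-hand side is increasing. Thus if $x\leq x_0$, the inequality \eqref{quad} also holds at $x_0$. In each case below we choose $k$ so that it fails there.

Let $g=2$ and suppose $N(\pi)\leq13^2$. We take $x_0=2.565>\log13$ and $k=\frac23$. By Fact \ref{numbers},
\[
(\alpha-x_0)^2>0.914^2>0.835,\qquad R_2(\tfrac23,x_0)<7.695-8.510+\frac6\pi<1.095 .
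\]
Since $0.715\times1.095<0.783$, this contradicts \eqref{quad}.

Let $g\geq3$ and suppose $N(\pi)\leq14^g$. We take $x_0=2.6391>\log14$, so that
\[
(\alpha-x_0)^2>0.8399^2>0.705 .
\]
Since $0.668\times1.036<0.693$, it suffices to find $k\leq\frac12$ with $R_g(k,x_0)<1.036$. For $g=3$ and $g=4$ we take $k=\frac12$:
\[
R_3(\tfrac12,x_0)<8.797-8.893+\frac{32}{9\pi}<1.036,\qquad
R_4(\tfrac12,x_0)<9.237-8.893+\frac2\pi<0.981 .
\]
For $g\geq5$ we take $k=3/(2g)$ and obtain
\begin{align*}
R_g(k,x_0)&<4x_0-9.660-\Big(2x_0-\frac{32}{3\pi}\Big)\frac1g+\frac{9\zeta(3)}{g^2}\\
&<0.897-\frac{1.88}{g}+\frac{10.82}{g^2}\ \leq\ 0.897+\frac{0.284}{g}\ <\ 0.954 .
\end{align*}

Finally, suppose $N(\pi)\leq(14.5)^g$. We take $x_0=2.6742>\log 14.5$ and again $k=3/(2g)$. The left-hand side of \eqref{quad} at $x_0$ exceeds $0.8048^2>0.647$. As $g\to\infty$, the right-hand side tends to a limit less than
\[
0.611\,(4x_0-9.660)<0.634 .
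\]
Hence $g$ is bounded, and so is $N(\pi)$. By Harish-Chandra's finiteness theorem \cite{HC}, there are only finitely many cuspidal representations of a given $\GL_{2g}$ with given archimedean component and conductor. This completes the proof. \qed

\section{Abelian varieties}\label{sectav}

For an abelian variety $A$ over $\Q$ and a prime $\ell$ we write $H^1(A):=H^1_{\text{\'et}}(A_{\overline\Q},\overline\Q_\ell)$. By Faltings \cite{Faltings} this Galois representation is semisimple, and for any two abelian varieties $A$, $B$ over $\Q$
\begin{equation}\label{faltings}
\dim{\rm Hom}_{{\rm Gal}(\overline\Q/\Q)}\big(H^1(B),H^1(A)\big)={\rm rank}\,{\rm Hom}(A,B).
\end{equation}

\begin{defn}\label{defaut}
We say that $A$ is \emph{automorphic} if the following holds for some prime $\ell\nmid N_A$ and some isomorphism $\overline\Q_\ell\simeq\C$. There is a decomposition $H^1(A)=V_1\oplus\dots\oplus V_t$ of Galois representations, and there are cuspidal representations $\pi_i$ of $\GL_{2g_i}$ of motivic weight one, such that for each $i$:
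\begin{enumerate}
\item the Euler factors of $L(V_i,s+\frac12)$ and $L(s,\pi_i)$ agree at almost all primes;
\item $N(\pi_i)$ is the conductor of $V_i$, taken over the primes different from $\ell$.
\end{enumerate}
\end{defn}

Langlands reciprocity, with local-global compatibility, predicts this for the decomposition of $H^1(A)$ into irreducible summands. The definition gives
\begin{equation}\label{product}
\dim A=\sum_i g_i,\qquad N_A=\prod_iN(\pi_i).
\end{equation}

We recall the situation for $\GL_2$ (see \cite{DS}). The dimension of $S_2(\Gamma_1(N))$ is the genus of $X_1(N)$. This genus is $0$ for $N\leq10$ and $N=12$, it is $1$ for $N=11$ and $N=14$, and it is $2$ for $N=13$. There are therefore exactly four newforms of weight $2$ and level at most $14$. Those of levels $11$ and $14$ correspond to the elliptic curves $X_0(11)$ and $X_0(14)$. The two conjugate newforms of level $13$ correspond to the two summands of $H^1(J_1(13))$. The surface $J_1(13)$ is simple over $\Q$ \cite{Ribet} and has conductor $13^2$ \cite{Carayol}.

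\begin{proof}[Proof of Theorem \ref{main}]
Let $e'$ be the number of indices $i$ for which $\pi_i$ is the representation of $\GL_2$ of level $11$. For these indices $V_i\simeq H^1(X_0(11))$, by semisimplicity and the Chebotarev density theorem. Hence $e'\leq e$ by \eqref{faltings}.

For every other index, Theorem \ref{mainaut} and the list above give $N(\pi_i)\geq13^{g_i}$. Equality holds only if $g_i=1$ and $\pi_i$ has level $13$. By \eqref{product},
\[
N_A\geq11^{e'}13^{g-e'}\geq11^e\,13^{g-e}.
\]

Suppose that $N_A=11^e\,13^{g-e}$. Then every $\pi_i$ is a representation of $\GL_2$ of level $11$ or $13$, so every $V_i$ embeds in $H^1(X_0(11))$ or in $H^1(J_1(13))$. By \eqref{faltings}, each simple factor of $A$ admits a nonzero homomorphism to $X_0(11)$ or to $J_1(13)$, and is thus isogenous to one of them. So $A$ is isogenous to $X_0(11)^e\times J_1(13)^{(g-e)/2}$. Conversely this product has conductor $11^e\,13^{g-e}$. This proves $(ii)$.

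Assertion $(i)$ follows, since $11^e\,13^{g-e}\geq11^g$ with equality only for $e=g$.
\end{proof}

\begin{cor}\label{cor14}
Let $A$ be a simple automorphic abelian variety of dimension $g$ over $\Q$ with $N_A\leq14^g$. Then either $A$ is isogenous to $X_0(11)$, $J_1(13)$ or $X_0(14)$, or one of the $\pi_i$ is a representation of $\GL_4$ with $170\leq N(\pi_i)\leq196$.
\end{cor}

\begin{proof}
By \eqref{product}, some $\pi_i$ satisfies $N(\pi_i)\leq14^{g_i}$. Theorem \ref{mainaut} gives $g_i\leq2$, and gives the stated range when $g_i=2$. When $g_i=1$, the representation $\pi_i$ comes from one of the four newforms above, and we conclude by \eqref{faltings}.
\end{proof}

\begin{rem}
$(i)$ We do not exclude the last alternative in Corollary \ref{cor14}.

$(ii)$ Theorem \ref{main}$(i)$ does not need a decomposition of $H^1(A)$. It suffices that $L(A,s+\frac12)$ agree at almost all primes with a product $\prod L(s,\pi_i)$, where the $\pi_i$ are cuspidal of motivic weight one and $N_A=\prod N(\pi_i)$. The inequality then follows as above. In the case of equality, $L(A,s)$ and $L(X_0(11),s)^g$ agree at almost all primes, and Faltings's isogeny theorem applies.
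\end{rem}

\appendix

\section{The explicit formula}\label{appexplicit}

Let $L(s)$ be an Euler product whose logarithmic derivative
\[
-\frac{L'}{L}(s)=\sum_{n\geq2}\frac{\Lambda(n)c(n)}{n^{s}}
\]
converges absolutely for $\re s>1$. Let $q\geq1$ and $\mu_1,\dots,\mu_d\geq0$, and put
\[
\xi(s):=q^{s/2}\prod_{j=1}^d\Gamma_\C(s+\mu_j)\,L(s).
\]
We assume that $\xi$ is either entire $(r=0)$, or meromorphic with simple poles at $0$ and $1$ and no other poles $(r=1)$. We also assume that $(s(s-1))^r\xi(s)$ has order one, and that $\xi(s)=\varepsilon\,\overline{\xi(1-\bar s)}$ with $|\varepsilon|=1$. The zeros $\rho$ of $\xi$ then lie in the strip $0\leq\re s\leq1$.

Let $F$ be a real, even, compactly supported function of class $C^2$ with $F(0)=1$, and let
\[
\Phi(s):=\int_\R F(y)\,e^{(s-1/2)y}\,dy .
\]
The real part of the explicit formula \cite[\S I.2]{Mestre} reads
\begin{equation}\label{explicit}
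\sum_\rho\re\Phi(\rho)+2\sum_{n\geq2}\frac{\Lambda(n)}{\sqrt n}F(\log n)\re c(n)
=\log q+r\big(\Phi(0)+\Phi(1)\big)-\sum_{j=1}^dJ_F(\mu_j),
\end{equation}
where the zeros are counted with multiplicity and
\begin{equation}\label{JF}
J_F(\mu):=2\log(2\pi)+2\int_0^\infty\Big(\frac{F(y)\,e^{-(\mu+1/2)y}}{1-e^{-y}}-\frac{e^{-y}}{y}\Big)dy .
\end{equation}

Let $\pi$ be cuspidal of motivic weight one. The assumptions above hold for $L(s,\pi)$, with $q=N(\pi)$ and $r=0$, by \cite{GJ,JS}. They hold for $L(s,\pi\times\tilde\pi)$, with $q=N(\pi\times\tilde\pi)$ and $r=1$, by the work of Jacquet, Piatetski-Shapiro and Shalika, Shahidi, M\oe glin and Waldspurger, and Gelbart and Shahidi. We refer to \cite{Cogdell} for an account of these results, and to \cite[\S4]{Chenevier} for their use in the explicit formula. In both cases the shifts $\mu_j$ are given by \eqref{gamma}.

\end{document}
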